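# Ising models, spanning forests and determinantal processes are Bernoulli over every countably infinite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a criterion for a finite-valued invariant process over an arbitrary countably infinite group to be isomorphic to a Bernoulli shift. It applies to the Ising plus state at every temperature, to free and wired random-cluster measures, and to Gibbs measures in Dobrushin's regime. It also applies to strongly Rayleigh processes, including determinantal processes and uniform spanning forests. Neither amenability nor soficity is assumed.

## 1. Introduction

Downarowicz, Thouvenot and Weiss [DTW] prove that, over an amenable group, a generic shift-invariant measure of entropy at least $c$ is Bernoulli. They use two tools of Ornstein theory. One is that factors of Bernoulli shifts are Bernoulli. The other is the very weak Bernoulli criterion, which they reach by borrowing a "past" from an orbit equivalent $\mathbb Z$-action.

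Neither tool is available for general groups. Seward [Se2] calls an Ornstein theory for nonamenable groups "an ambitious long-term goal". This paper supplies one part of such a theory: a way to prove that naturally occurring processes are Bernoulli.

### Previous results

For amenable groups the theory is due to Ornstein and Weiss [OW]. In that setting, Bernoullicity is known for the Ising plus state [Ad] and for determinantal processes [LyS, LT].

For general groups, Bernoulli shifts of equal base entropy are isomorphic, by Seward [Se1], who completed work of Stepin and Bowen. The converse holds for sofic groups [Bo1]. Seward also extended Sinai's factor theorem [Se2]. Some special algebraic actions are known to be Bernoulli through explicit codings [LiS].

For the standard probabilistic models on nonamenable groups, the strongest results I know say that they are *factors* of Bernoulli shifts. This was proved for Ising and random-cluster measures by Häggström, Jonasson and Lyons [HJL]. It was proved in 2026 for the free uniform spanning forest and for strongly Rayleigh processes [OA]. Isomorphism does not follow: Popa [Po] showed that factors of Bernoulli shifts need not be Bernoulli.

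### New results

**Theorem A.** *Let $G$ be a countably infinite group. Each of the following measures, unless it is a point mass, is isomorphic as a $G$-system to a Bernoulli shift of finite base entropy.*

1. *The plus and minus states of the ferromagnetic Ising model on a locally finite Cayley graph of $G$, for every $0\le\beta<\infty$ and every external field.*
2. *The free and wired random-cluster measures on such a graph, for $0<p<1$ and $q\ge1$.*
3. *The Gibbs measure on $A^G$, with $A$ finite, of an invariant absolutely summable interaction satisfying Dobrushin's uniqueness condition. This includes every finite-range interaction at high temperature.*
4. *Every invariant strongly Rayleigh measure on $\{0,1\}^{G\times\{1,\dots,d\}}$. This includes the determinantal measure of every equivariant positive contraction.*
5. *The free and wired uniform spanning forests of a locally finite Cayley graph of $G$.*

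By [Bo1, Se1], over a sofic group all these systems are therefore classified by sofic entropy.

For example, consider the symmetric two-state Markov chain on the free group of rank $r\ge2$, with flip probability $\varepsilon$ satisfying $0\le1-2\varepsilon\le 1/(2r-1)$. It is the unique Ising state, so it is Bernoulli. The base entropy is its $f$-invariant [Bo2], namely $rH(\varepsilon,1-\varepsilon)-(r-1)\log2$.

Theorem A follows from a criterion with two hypotheses, defined in Section 2. Condition (T) says that the process stays tail trivial after part of it is revealed. Condition (I) says that, when read in a random order, it is determined by its innovations.

**Theorem B.** *An essentially free finite-valued invariant process satisfying (T) and (I) is isomorphic to a Bernoulli shift of finite base entropy.*

Product measures satisfy both conditions. The theorem does not decide whether every factor of a Bernoulli shift over a free group is Bernoulli (see [Ly]).

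### Method and credits

We study procedures that read the process $x$ while writing an exactly i.i.d. process $z$, never writing more entropy than they read. Each such procedure can be perturbed so that $z$ is nearly a function of $x$. It can also be perturbed so that $x$ is nearly a function of $z$. Alternating the two perturbations gives an isomorphism.

The outline is the Burton–Rothstein approach to Ornstein's theorem (see [BKS]). Random orders as a substitute for the past go back to Kieffer, and a different substitute is central in [Se2]. Reconstruction from innovations is Rosenblatt's idea, and Brownian versions give the factor maps of [NSZ, OA]. We also use random coding from information theory, the random colouring argument of Abért and Weiss [AW], and algorithms that read few input bits, as in [BSW].

## 2. The criterion

Let $G$ act on a countable set $V$ of *sites*, with finite stabilizers and finitely many orbits. Let $V_0$ be a set of orbit representatives. Let $A$ be a finite linearly ordered set, $\mu$ an invariant probability measure on $A^V$, and $x\sim\mu$. A partial configuration $x_S$ is understood to record its domain $S$.

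We use the following conventions.

- A *field* is a random family $(\xi_g)_{g\in G}$ depending equivariantly on the sample point. Objects attached to $g$ are viewed from $g$. Thus a field of sets $B_g\subset gF$, with $F$ finite, is finite-valued.
- A *noise* is an i.i.d. field with atomless marginal, usually uniform on $[0,1]$. Countably many noises can be combined into one. *Fresh* means independent of everything previously introduced.
- A *local* function depends on finitely many coordinates.
- $\|\cdot\|$ is total variation distance, and $H(\cdot\mid\cdot)$ is mean conditional entropy.
- *Mass transport* is the identity $\mathbb E\sum_g f(e,g)=\mathbb E\sum_g f(g,e)$ for equivariant $f\ge0$.

An **exploration** consists of a random variable $w$ independent of $x$ and sets $\emptyset=P_0\subset\dots\subset P_k=P\subset V$, where $P_{i+1}$ is a measurable function of $(w,x_{P_i})$. Its *history* is $\mathcal H=\sigma(w,x_P)$. Its *posterior* $\kappa$ is the law of $x$ given $\mathcal H$. Revealing a further $\mathcal H$-measurable set $S$ changes the posterior to $\kappa(\cdot\mid x_S)$. The exploration is *equivariant* if $w$ is a noise and the sets are chosen equivariantly.

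> **(T)** The posterior of every exploration is almost surely tail trivial.

In particular, (T) implies that $\mu$ is tail trivial, hence mixing.

After an equivariant exploration, a **block system** is an $\mathcal H$-measurable field of pairwise disjoint, possibly empty sets $B_g\subset gF\setminus P$. Here $F\subset V$ is finite and linearly ordered.

Put $S=\bigcup_g B_g$. Order the blocks by a fresh noise $t$ of *times*, and order the sites within $B_g$ by the order of $F$. For $s\in S$, let $q_s$ be the law of $x_s$ given $\mathcal H$, $t$ and the symbols at earlier sites. With fresh independent uniform variables $v'_s$, define the *innovations*
$$u_s=q_s\{a:a<x_s\}+v'_s\,q_s\{x_s\}.$$
Then $x_s$ is the $u_s$-quantile of $q_s$, and $u_s$ is uniform given all earlier symbols and innovations. Applying this to finitely many sites, from last to first, gives:

**(1)** Given $\mathcal H$ and $t$, the innovations outside an initial segment $J$ of $S$ are i.i.d. uniform and independent of $(x_J,u_J)$.

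> **(I)** For every equivariant exploration and every block system, $x_S$ is measurable with respect to $\mathcal H\vee\sigma(t,u)$.

Until Section 7 we assume that $\mu$ is essentially free and satisfies (T) and (I).

**Lemma 1 (continuity of posteriors).** *Consider explorations with data $(\mathcal H_n,P_n,\kappa_n)$ and $(\mathcal H,P,\kappa)$. Let $\phi_n,\phi$ take values in a fixed finite subset of $\mathbb R$ and be measurable with respect to the respective histories. If $(x,P_n,\phi_n)\to(x,P,\phi)$ in law, then for every local $f$,*
$$\limsup_n\|\kappa_n(f)-\phi_n\|_{L^2}\le\|\kappa(f)-\phi\|_{L^2}.$$

*Proof.* Let $\Lambda\subset V$ be finite. Changing $x$ on $\Lambda\setminus P$ does not change the course of the exploration. Conditioning first on $w$ and $x_{V\setminus\Lambda}$ therefore gives
$$\mathbb E[f\mid\mathcal H,x_{V\setminus\Lambda}]=f_\Lambda(x,P):=\sum_{R\subset\Lambda}1_{\{P\cap\Lambda=R\}}\,\mu(f\mid x_{R\cup(V\setminus\Lambda)}).$$
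The same holds for each $n$, so
$$\|\kappa_n(f)-\phi_n\|_{L^2}\le\|f_\Lambda(x,P_n)-\phi_n\|_{L^2}.$$
The law of $x$ is fixed, so convergence in law extends to test functions that are merely bounded and measurable in $x$. Hence the right side tends to $\|f_\Lambda(x,P)-\phi\|_{L^2}$. Finally, $f_\Lambda(x,P)=\kappa(f\mid x_{V\setminus\Lambda})\to\kappa(f)$ as $\Lambda\uparrow V$, by (T). ∎

## 3. Schemes

### Definition

A *layer* is a finite probability space $(L_j,\nu_j)$. Its *cells* are the pairs $(g,j)$ with $g\in G$. For a set $C$ of cells, $\nu^C$ is the corresponding product measure.

A **scheme** has finitely many layers, a *public noise* $w$ independent of $x$, and a finite sequence of rounds. At each stage there is a history $\mathcal H$, a set $P$ of sites already read, and a partial configuration $z$ on the set $Q$ of cells already written. Initially $\mathcal H=\sigma(w)$ and $P=Q=\emptyset$.

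A **round** consists of the following.

**(R1)** A block system $(B_g)$, and an $\mathcal H$-measurable field of pairwise disjoint sets $C_g$ of unwritten cells. The cells of $C_g$ lie over $gE$ for a fixed finite $E\subset G$.

**(R2)** A fresh noise $t$, which defines an order $\prec$ on $G$, and a fresh *private noise* $v$. Put
$$P_g=P\cup\bigcup_{g'\prec g}B_{g'},\qquad \mathcal F_g=\mathcal H\vee\sigma(x_{P_g}).$$
Each $g$ writes $z_{C_g}=\psi_g(x_{B_g},v_g)$. The maps $\psi_g$ form a field, $\psi_g$ is $\mathcal F_g$-measurable, and the law of $z_{C_g}$ given $\mathcal F_g$ must be $\nu^{C_g}$.

**(R3)** The *budget condition*. With $S=\bigcup B_g$, put
$$r=\mathbb E H(\nu^{C_e}),\qquad \underline h=H(x_{B_e}\mid\mathcal H,x_{S\setminus B_e}),\qquad \bar h=H(x_{B_e}\mid\mathcal H).$$
Either the round writes nothing, or $r<\underline h$.

The new history is $\mathcal H\vee\sigma(t,v,x_S)$. It is again the history of an equivariant exploration.

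A *sweep* is defined like a round, but without (R3), and with $\prec$ any linear order obtained equivariantly from fresh noise.

Any equivariant $\mathcal H$-measurable set of unread sites can be read in a round that writes nothing. Simply assign the site $s$ to the element $g$ with least $w_g$ among those with $s\in gV_0$. We may also add independent public noise, or unwritten layers, to any scheme.

Let $p_g$ be the law of $x_{B_g}$ given $\mathcal F_g$. The conditional law of $(x_{B_g},v_g)$ remains $p_g\otimes\mathrm{Leb}$ if we also condition on the order and on all $v_{g'}$ with $g'\ne g$. Hence, given $\mathcal H$, the outputs $z_{C_g}$ are independent with laws $\nu^{C_g}$.

Let $\hat z$ be the final $z$, with its unwritten cells filled by fresh independent symbols of laws $\nu_j$. Backward induction on the rounds gives:

**(2)** Given the history at any stage, the symbols of $\hat z$ in the cells then unwritten are independent with laws $\nu_j$.

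Thus $\hat z$ is i.i.d. Moreover, appending rounds does not change the joint law of the earlier history and $\hat z$. A layer is *complete* if all its cells are almost surely written.

### Slicing

A round can be cut into $N$ rounds without changing the joint law of anything it produces. Make the labels $\ell_g=\lceil Nt_g\rceil$ public. In slice $i$, let only those $g$ with $\ell_g=i$ act, and reconstruct $t_g$ from $\ell_g$ and the fresh time of that slice.

The function
$$h(\tau)=H\big(x_{B_e}\mid\mathcal H,\ t,\ (x_{B_g}:g\ne e,\ t_g\le\tau)\big)$$
is nonincreasing, with $h(1)=\underline h$. Slice $i$ has parameters
$$r_i=\frac rN,\qquad \underline h_i=\frac{h(i/N)}N,\qquad \bar h_i=\frac{h((i-1)/N)}N.\tag{3}$$
So every slice satisfies (R3).

### Approximation

We write $\Sigma_n\to\Sigma$ if the following two conditions hold.

- Each $\Sigma_n$ has the layers of $\Sigma$, and possibly extra ones. All extra layers, and all layers complete in $\Sigma$, are complete in $\Sigma_n$.
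- To each finite-valued $\mathcal H$-measurable field $\xi$ are assigned $\mathcal H_n$-measurable fields $\xi^n$, its *copies*. Jointly for any finitely many fields, $(x,P_n,z_n,\xi^n)\to(x,P,z,\xi)$ in law. Here $z_n$ is restricted to the layers of $\Sigma$.

The convergence then holds jointly with $\hat z$. It suffices to give copies of a countable family of fields generating $\mathcal H$. Indeed, any other field can be approximated by local functions of that family, with the approximation improving sufficiently slowly in $n$. By a diagonal argument, approximations can be composed. Real-valued fields are copied digit by digit.

An approximation is **decodable from** invariant $\sigma$-algebras $\mathcal G_n$ if each $\xi^n_e$ agrees with a $\mathcal G_n$-measurable variable with probability tending to one. Again it suffices to check a generating family.

We will repeatedly use the fact that finitely many strict inequalities on probabilities of local events persist in sufficiently close approximations.

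**Lemma 2 (transport).** *Let $\Sigma_n\to\Sigma$, and let $\Sigma'$ be $\Sigma$ followed by a round. For large $n$, one can append a round to $\Sigma_n$ so that $\Sigma'_n\to\Sigma'$, retaining the old copies.*

*The same holds for sweeps. In that case, if the given sweep is ordered by i.i.d. times $t$, one may prescribe any orders $\prec_n$ and copies $t^n$, built from fresh noise, such that $(t^n,\prec_n)\to(t,\prec)$ in law. If $\Sigma_n=\Sigma$, the sets $B_g,C_g$ can be left unchanged.*

*Proof.* Take copies of $B$ and $C$. Delete from them every element that is already used or is claimed twice. If the round completes layer $j$, add $(g,j)$ to $C_g^n$ whenever that cell would otherwise remain unwritten. If the round writes nothing, take $C^n$ empty. Each correction is triggered by a local event whose probability tends to zero, so the corrected fields are still copies.

Use the new times and private noise as copies of $t$ and $v$. Each coordinate of $x_{P_e^n}$ is a local function of the data just chosen. So $x_{P_e^n}$ converges jointly with those data to $x_{P_e}$.

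Give maps $\psi$ the separable metric $\max_a\mathrm{Leb}\{v:\psi(a,v)\ne\psi'(a,v)\}$. Fix $\varepsilon>0$. Approximate $\psi_e$ and $p_e$ within $\varepsilon$ in $L^2$ by $\psi'$ and $p'$. We take these to be local functions of $x_{P_e}$ and of finitely many finite-valued $\mathcal H$-measurable fields, including $B$ and $C$. We may assume that the values of $\psi'$ use only finitely many digits of $v_e$. Evaluating the same functions on the copies gives $\mathcal F^n_e$-measurable $\psi'^n$ and $p'^n$.

Lemma 1, applied to the conditional law of $x_F$, gives
$$\limsup_n\mathbb E\|p_e^n-p'^n\|=O(\varepsilon).$$
By convergence in law, $\psi'^n$ sends $p'^n\otimes\mathrm{Leb}$ to within $O(\varepsilon)+o(1)$ of $\nu^{C^n_e}$ in mean. The same therefore holds for $p_e^n\otimes\mathrm{Leb}$.

This last measure is atomless. So we can make the image exactly $\nu^{C^n_e}$ by measurably reassigning the excess mass of overrepresented outputs. This changes the output with probability $O(\varepsilon)+o(1)$. Extend equivariantly, and let $\varepsilon\to0$ slowly. This gives (R2) and the required convergence.

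Clearly $r_n\to r$. Lemma 1, applied after revealing $S_n\setminus B_e^n$, gives $\underline h_n\to\underline h$. So (R3) persists. ∎

## 4. Random coding within a round

**Lemma 3.** *Let $\alpha,\beta$ be finite-valued random variables, where $\alpha$ has values in $\mathbb N$ and law $\pi$. Let $y$ be independent of $\alpha$. Define a codebook $c=(c_k)_{k\in\mathbb N}$ by $c_\alpha=y$, the other entries being fresh independent copies of $y$. Then $c$ is i.i.d. and independent of $\alpha$. For every set $\mathcal T$ of values of $\beta$ and every $\varepsilon>0$,*
$$\|\mathrm{Law}(c,\beta)-\mathrm{Law}(c)\otimes\mathrm{Law}(\beta)\|\le\mathbb P(\beta\notin\mathcal T)+\mathbb P(\pi(\alpha)>\varepsilon)+\sqrt{\varepsilon|\mathcal T|}.$$

*Proof.* The first assertion is immediate. We have
$$\mathbb P(\beta=b\mid c)=\sum_k\pi(k)\,\mathbb P(\beta=b\mid\alpha=k,\ y=c_k),$$
which is a sum of independent terms. The terms with $b\notin\mathcal T$ or $\pi(k)>\varepsilon$ contribute at most the first two quantities in the bound. For $b\in\mathcal T$, the remaining sum has variance at most $\varepsilon\,\mathbb P(\beta=b)$. Sum the standard deviations and apply Cauchy–Schwarz. ∎

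**Lemma 4.** *Let $\Sigma'$ consist of a scheme $\Sigma$, with history $\mathcal H$, followed by one round.*

**(a)** *There is an approximation of $\Sigma'$, obtained from $\Sigma$ by adding public noise $w^+$ and finitely many rounds, that is decodable from $\mathcal H\vee\sigma(w^+,x)$.*

**(b)** *Let $y$ be a field with values in a finite set $Y$, where $y_g$ is an $\mathcal F_g$-measurable function of $(x_{B_g},v_g)$. Suppose $(z_{C_g},y_g)$ has law $\nu^{C_g}\otimes\mathrm{Unif}(Y)$ given $\mathcal F_g$. Let $0<\rho<1$, and suppose that*
$$\bar h=0\quad\text{or}\quad(1-\rho)(\bar h-r)<\underline h-r.\tag{4}$$
*Then $\Sigma'$ has an approximation obtained from $\Sigma$ by adding public noise $w^+$, at most one layer, and one round, with the following property. There are events $D_n\in\sigma(w^+)$ with $\mathbb P(D_n)\to1-\rho$ on which $y_e^n$ equals a function of $(w^+,C,\hat z_n)$, except with probability $o(1)$.*

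*Proof.* In case (a) put $m=n$. In case (b) put $m=\lceil(1-\rho)n\rceil$. In case (b) with $\bar h>0$, choose a new layer whose entropy $\theta$ satisfies
$$(1-\rho)(\bar h-r)<\theta<\underline h-r.\tag{5}$$
Otherwise add no layer and put $\theta=0$.

**Step 1: grouping distant blocks.** Let $E_n\uparrow G$ be finite symmetric sets, growing as fast as Step 2 requires. From public noise we can equivariantly partition $G$ into classes of size $n$ such that $g^{-1}g'\notin E_n$ for distinct members of a class.

To do so, take a finite Borel proper colouring of the $E_n$-graph of the free Bernoulli action. Each colour meets almost every orbit in an empty or infinite set, which can be split measurably into $n$-element classes [KM, §§4, 7].

Break the classes of very large diameter into singletons. We can do this so that classes have finitely many shapes and $e$ is a singleton with probability $o(1)$. Order each class using public noise, and call its first member its *leader*. Let $\Pi$ denote these ordered classes.

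Order the classes by the fresh times of their leaders. This defines an order $\prec_n$ on $G$. Let $t^n_g$ be the time of the leader of $g$. Then $(t^n,\prec_n)\to(t,\prec)$ in law.

Lemma 2 gives sweeps in these orders, with the same sets $B_g,C_g$, that approximate the given round. In case (b), apply it with $y$ treated as a temporary extra layer. The hypothesis on the law of $(z_{C_g},y_g)$ then holds exactly in the sweeps.

**Step 2: entropy estimates.** Condition on $\Pi$, and let $K=(g_1,\dots,g_n)$ be the class containing $e$. Put $\mathcal F_K=\mathcal F_{g_1}\vee\sigma(\Pi)$. In the sweep, write
$$a_i=x_{B_{g_i}},\qquad b_i=z_{C_{g_i}},\qquad a=(a_1,\dots,a_n).$$
Let $\zeta$ be fresh symbols for the new layer over $K$, and put $b=(b_1,\dots,b_n,\zeta)$. Error terms below are in probability.

The three fields
$$\iota_g=-\log\kappa(x_{B_g}\mid x_{S\setminus B_g}),\qquad -\log\kappa(x_{B_g}),\qquad H(\nu^{C_g})$$
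are square integrable, with means $\underline h$, $\bar h$ and $r$. They are independent of $\Pi$. They live on the product of $\mu$ with a Bernoulli shift, which is mixing. By Chebyshev's inequality, each of their sums over $g_1,\dots,g_m$ is $m$ times its mean, up to $o(n)$.

Given $\mathcal F_K$, the $b_i$ are independent with laws $\nu^{C_{g_i}}$. Hence
$$-\log\mathbb P(b_1,\dots,b_m\mid\mathcal F_K)=mr+o(n).\tag{6}$$
Also $\prod_{i\le m}\kappa(a_i)=e^{-m\bar h+o(n)}$, which gives:

**(7)** With probability $1-o(1)$, the tuple $(a_1,\dots,a_m)$ lies in an $\mathcal F_K$-measurable set of size at most $e^{m\bar h+o(n)}$.

We also claim that
$$-\log\mathbb P(a\mid\mathcal F_K)\ge n\underline h-o(n).\tag{8}$$
Let $q$ be the law of $a$ under $\kappa$ given all blocks not belonging to $K$. The ratio $\mathbb P(a\mid\mathcal F_K)/q(a)$ has mean at most one. So it is at most $n$ with probability at least $1-1/n$.

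Expand $q(a)$ by the chain rule. The conditioning in the $i$th factor is contained in $x_{S\setminus B_{g_i}}$. It includes all of that configuration in a neighbourhood of $g_i$, and the neighbourhood can be made as large as we like by choosing $E_n$ large. By martingale convergence, we can therefore choose $E_n$ so that $-\log q(a)=\sum_i\iota_{g_i}+o(1)$. This proves (8).

**Step 3: codebooks.** Work conditionally on $\mathcal F_K$, and put $v_K=(v_{g_i})_{i\le n}$. We construct a codebook $c$ that is within $o(1)$ of being independent of $a$, and within $o(1)$ of being independent of $b$.

In case (a), apply Lemma 3 with $\alpha=a$, $\beta=b$ and planted entry $v_K$. If the round writes nothing, $\beta$ is constant. Otherwise (6), (8) and $r<\underline h$ make the bound $o(1)$.

In case (b), apply it with
$$\alpha=(b_1,\dots,b_m,\zeta),\qquad\beta=(a_1,\dots,a_m),$$
and planted entry $(y_{g_1},\dots,y_{g_m})$. This entry is independent of all of $b$, so $c$ is independent of $b$. If $\bar h=0$, then $\beta$ is conditionally constant. Otherwise $\alpha$ has probability $e^{-mr-n\theta+o(n)}$, and (5) and (7) make the bound $o(1)$. The codebook is built from $\beta$ and from randomness independent of $a$. So the same bound holds with $a$ in place of $\beta$.

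In both cases, enumerate the values of $\alpha$ equivariantly, using only the ordered class and the sites or cells that $\alpha$ occupies.

Now make the independence exact. By maximal coupling conditional on $a$, change $c$ with probability $o(1)$ to a codebook $c'$ of the same law that is independent of $a$. It is still within $o(1)$ of being independent of $b$. By maximal coupling conditional on $c'$, change $b$ with probability $o(1)$ to a variable $b'$ of the same law that is independent of $c'$. These couplings depend measurably on the conditional laws.

**Step 4: the new round.** Include in the public noise an independent codebook for each element of $G$. Give the leader of $K$ all blocks and cells of $K$, including the new cells. The other members get empty sets.

The leader uses its private noise to sample $(v_K,b')$ from the conditional law constructed in Step 3, given $\mathcal F_K$, the observed $a$, and its public codebook $c'$. It then writes $b'$. Singletons act as in the sweep, and write an independent symbol in the new layer.

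Since $c'$ was independent of $a$, this reproduces the joint law of Step 3. Since $b'$ was independent of $c'$, condition (R2) holds even though the codebooks are public.

Distinct classes use independent codebooks and private noise. So the sampled $v_g$ are i.i.d. uniform given $x$, $\mathcal H$, $\Pi$ and the times. Thus the new history contains an exact copy of the sweep. The symbol actually written in a given cell differs from the sweep's symbol with probability $o(1)$.

By mass transport, the new writing rate is $r+\theta$. The chain rule gives
$$H_\kappa\big(a\mid\text{blocks outside }K\big)\ge\sum_{g\in K}H_\kappa(x_{B_g}\mid x_{S\setminus B_g}).$$
By mass transport again, the new value of $\underline h$ is at least the old one. So (R3) holds, by (5) when a layer was added. We have obtained schemes approximating $\Sigma'$.

**Step 5: decoding.** With probability $1-o(1)$, the planted entry can be looked up in the public codebook.

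In case (a), this recovers the copy of $v$ from $\mathcal H$, $w^+$ and $x$. Cut the new round into $2^n$ slices, which makes the first $n$ digits of $t^n$ public. The history of $\Sigma'$ is generated by $\mathcal H,t,v,x_S$, so (a) follows.

In case (b), the index $\alpha$ is read from $\hat z_n$ using $C$ and $\Pi$. Let $D_n$ be the event that $e$ is among the first $m$ members of an $n$-element class. ∎

## 5. Recovering a round from its output

This is the only place where (I) is used.

**Lemma 5.** *Let $\Sigma'$ consist of a scheme $\Sigma$, with history $\mathcal H$, followed by one round. There is an approximation of $\Sigma'$, obtained from $\Sigma$ by adding public noise $w^+$, layers and rounds, that is decodable from $\mathcal H\vee\sigma(w^+,\hat z_n)$.*

*Proof.* **Step 1: separating the output from the remaining randomness.** Enlarge the private noise to include the uniform variables that define the innovations. Let $U_g\in[0,1]^F\times[0,1]$ list the innovations in $B_g$, padded by fresh uniform variables, followed by $v_g$.

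Then $U_g$ is an $\mathcal F_g$-measurable function of $x_{B_g}$ and the private noise, and it is uniform given $\mathcal F_g$. Conversely, $p_g$ and $U_g$ determine $x_{B_g}$. Thus
$$z_{C_g}=\Psi_g(U_g),$$
where $\Psi_g$ is an $\mathcal F_g$-measurable map sending Lebesgue measure to $\nu^{C_g}$.

By (I), $x_S$ is determined by $\mathcal H,t,U$. By the independence in (1), $x_{P_e}$ is already determined by $\mathcal H$, $t$ and $(U_g)_{g\prec e}$. Hence so is $\Psi_e$.

Write $t^{(k)}$ for $t$ truncated to $k$ binary digits. The $\sigma$-algebras
$$\mathcal H\vee\sigma(t^{(k)})\vee\sigma\big(U_g:t_g^{(k)}<t_e^{(k)}\big)\tag{9}$$
increase to the $\sigma$-algebra just described. So for large $k$ we can approximate $\Psi_e$ by a map $\tilde\Psi_e$ measurable with respect to (9). We take its values in a countable dense family of maps sending Lebesgue measure to $\nu^{C_e}$.

For each map in that family, choose a companion map into $[0,1]$ such that the pair is a measure isomorphism onto $\nu^{C_e}\otimes\mathrm{Leb}$. Replace the output by $\tilde\Psi_g(U_g)$. This changes it with arbitrarily small probability. Let $y_g$ be the value of the companion map at $U_g$.

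By induction over the $2^k$ values of $t^{(k)}$, the field $U$ is now determined by $\mathcal H,t,\hat z,y$. By (I), so is the entire history of $\Sigma'$.

For any power of two $N\ge2^k$, this modified procedure is a valid sequence of $N$ slices. Indeed, $\tilde\Psi_g$ is known before the slice in which $g$ acts, which gives (R2). The parameters are still those in (3). The joint law of the variables above does not depend on $N$.

**Step 2: choosing the parameters.** Fix a finite-valued field $\xi$ measurable in the history of $\Sigma'$, and fix $\varepsilon>0$. By Step 1, there are a finite-valued $\mathcal H$-measurable field $\eta$, truncations $[t],[y]$ to finitely many digits, and a local function $f$ such that
$$\mathbb P\big(\xi_e\ne f(\eta,\hat z,[t],[y])\big)<\varepsilon.\tag{10}$$
Let $E\subset G$ be the window of $f$. Choose $\rho$ with $3\rho|E|<\varepsilon$.

Call a slice *good* if it satisfies (4). The function $h(\tau)-r$ is nonnegative and nonincreasing. By (R3), it vanishes only where $h(\tau)=0$. Almost every $\tau$ is either a continuity point at which this function is positive, or an interior point of its zero set. In either case, (3) shows that the slice containing $\tau$ is good for all large $N$.

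Choose $N$ so large that $[t]$ is public and fewer than $\rho N$ slices are bad.

**Step 3: encoding $[y]$.** Treat the good slices from last to first. In slice $i$, apply Lemma 4(b) to $[y]$, using digits of the private noise for the inactive $g$. Then transport all later rounds by Lemma 2. The slice being treated is still in its original form, so it satisfies (4).

The event $D_n$ of Lemma 4(b) is independent of $\ell_e$. So for a sufficiently close approximation,
$$\mathbb P(\ell_e=i,\ [y]_e\ne d_i)<2\rho/N,\tag{11}$$
where $[y]$ now denotes its copy. Here $d_i$ can be taken to be a local function of $\hat z$, $C$ and finitely many digits of public noise.

At each stage, approximate closely enough to preserve (10), the inequalities (11) already obtained, and any prescribed closeness to $\Sigma'$. The history $\mathcal H$ and the existing public noise are never altered.

At the end, $[y]_e$ can be recovered from $\mathcal H$, the public noise and $\hat z$ with error probability below $3\rho$. By (10), the copy of $\xi_e$ can be recovered with error probability below $2\varepsilon$. Now let $\varepsilon\to0$ while $\xi$ runs through an increasing generating family. ∎

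## 6. Removing the public noise

**Proposition 6.** *Every scheme has an approximation decodable from $\sigma(x)$, and an approximation decodable from $\sigma(\hat z_n)$.*

*Proof.* We use induction on the number of rounds.

**No rounds.** We must imitate the public noise while reading a set of sites of vanishing density.

We use the following argument from [AW]. Let $E\subset G$ be finite. Let $M$ be a finite-valued field, jointly invariant with $x$. Suppose its law is atomless and its translates $g^{-1}M$, $g\in E$, are almost surely distinct. Then for every finite set $W$, there are $W$-valued factors $\tilde w$ of $M$ for which $(x,\tilde w_E)$ is arbitrarily close in law to $\mu\otimes\mathrm{Unif}(W)^E$.

To see this, let $\eta_g$ be the pattern of $M$ seen from $g$ in a large window. Put $\tilde w_g=\chi(\eta_g)$, where $\chi$ is a uniformly random map from patterns to $W$. In two independent samples of $(x,M)$, the $2|E|$ relevant patterns are distinct with probability tending to one as the window grows. Hence the probability of each cylinder, regarded as a function of $\chi$, has mean tending to the product value and variance tending to zero. So some deterministic $\chi$ works.

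It remains to produce a suitable $M$. Choose $s_0\in V$ and $a\in A$ with $0<\mu(x_{s_0}=a)<1$. For small $\delta>0$, put $S=\{gs_0:w_g<\delta\}$. This is a sparse i.i.d. subset of the orbit of $s_0$.

*Decoding from $\hat z$.* Read $S$ in one round, with blocks $B_g\subset\{gs_0\}$. By tail triviality, $H(x_{s_0}\mid x_{V\setminus\Lambda})>0$ for some finite $\Lambda$. With positive probability, $B_e=S\cap\Lambda=\{s_0\}$. Hence $\underline h>0$.

We may therefore write in this round a complete new layer of sufficiently small positive entropy, independently of $x$. Take $M$ to be that layer, and let $\delta\to0$.

*Decoding from $x$.* By freeness, there is a cylinder $Z_0$ of positive measure with $kZ_0\cap Z_0=\emptyset$ for all $k\in EE^{-1}\setminus\{e\}$. Choose widely separated sites $s_1,\dots,s_n$ in the orbit of $s_0$, and put
$$Z=Z_0\cap\{x_{s_1}=\dots=x_{s_n}=a\},\qquad M_g=1_{\{x\in gZ\}}.$$
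By tail triviality, we can make $Z_0,x_{s_1},\dots,x_{s_n}$ as nearly independent as we wish. In particular, $0<\mu(Z)<1$. The law of $M$ is mixing and is not a point mass, so it is atomless.

For $k\in EE^{-1}\setminus\{e\}$ we have
$$\mathbb P(M_{kg}\ne M_g)=\mu(g^{-1}kgZ\,\triangle\,Z).$$
This is bounded away from zero for infinitely many $g$. If $k$ has finite conjugacy class, take $g$ in its infinite centralizer. Otherwise use mixing. So the tail event that $M_{kg}\ne M_g$ for infinitely many $g$ has positive probability, hence probability one. The required translates of $M$ are therefore distinct.

We can compute $M$ in two rounds that write nothing. First read $S$. Call $g$ a *candidate* if no site of $S\cap\{gs_1,\dots,gs_n\}$ shows a symbol other than $a$. Then, for each candidate $g$, read all remaining sites on which $gZ$ depends.

For fixed $\delta$ and sufficiently separated $s_i$, the probability of being a candidate is exponentially small in $n$. Each site is relevant to only $O(n)$ elements $g$. So each site is read with probability $O(\delta)+o(1)$. Let $n\to\infty$ and then $\delta\to0$. This completes the base case.

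**Induction step.** Let $\Sigma'$ be $\Sigma$ followed by a round. Lemma 4(a), respectively Lemma 5, gives $\Sigma'_n\to\Sigma'$. This approximation is decodable from $\mathcal H\vee\sigma(w^+)$ together with $x$, respectively $\hat z_n$.

Fix $n$. Let $\Sigma^+$ be $\Sigma$ with the additional public noise and layers of $\Sigma'_n$, the latter unwritten. It has fewer rounds than $\Sigma'$. By induction, it has an approximation decodable from $x$, respectively from $\hat z$. Use Lemma 2 repeatedly to append the remaining rounds of $\Sigma'_n$. This gives $\Sigma'_{n,l}\to\Sigma'_n$ as $l\to\infty$.

Copies of fields from $\Sigma^+$ remain decodable. In the second case this follows from (2).

Replace the decoders for $\Sigma'_n$ by local functions of finite-valued fields, at an arbitrarily small cost in error probability. They then work on $\Sigma'_{n,l}$ for large $l$. Compose them with the decoders for $\Sigma^+$, and diagonalize. ∎

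### Proof of Theorem B

Start with the scheme that has no layers and no rounds. At stage $k$, suppose we have a scheme all of whose layers are complete.

Append a round that reads all remaining sites, so that $x$ is measurable in the history. Pass to an approximation decodable from $\hat z=z$. A copy of $x_{V_0}$ agrees with $x_{V_0}$ with probability tending to one. So we obtain a scheme, with all layers complete, and a local function $f_k$ such that
$$\mathbb P\big(x_{V_0}\ne f_k(z)\big)<1/k.$$

Let $m_k$ be the number of layers of this scheme. Now pass to an approximation decodable from $x$. This gives a local function $f'_k$ such that
$$\mathbb P\big((z_{(e,j)})_{j\le m_k}\ne f'_k(x)\big)<1/k.$$
Choose both approximations close enough to preserve all earlier inequalities.

Let $(L,\nu)$ be the product of all layers ever introduced. At every stage, fill the layers not yet introduced with independent symbols. By (2), this gives a joining of $\mu$ and $\nu^G$.

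Take a weak limit of these joinings. It satisfies all the displayed inequalities, with $\le$ in place of $<$. By invariance, $x$ and $z$ are then measurable functions of each other. So the limit is the graph of an isomorphism between $(A^V,\mu)$ and $(L^G,\nu^G)$.

Finally, in each of these schemes, mass transport and (R3) give
$$\sum_jH(\nu_j)=\sum_{\text{rounds}}r\le\log|A|\sum_{\text{rounds}}\mathbb E|B_e|\le|V_0|\log|A|.$$
So $H(\nu)<\infty$. ∎

## 7. Proof of Theorem A

### 7.1 Monotone systems

Let $A=\{0,1\}$. For finite $\Lambda\subset V$, let $\mu_\Lambda$ be strictly positive measures on $A^\Lambda$ satisfying the FKG lattice condition. Suppose that for $\Lambda\subset\Lambda'$, the measure $\mu_\Lambda$ is $\mu_{\Lambda'}$ conditioned to equal $1$ off $\Lambda$. Let $\mu=\lim_\Lambda\mu_\Lambda$.

The plus state and the wired random-cluster measure have this form. So do the minus state and the free measure, after exchanging $0$ and $1$.

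The lattice condition implies that conditional laws are stochastically increasing in the conditioning [Gr, Chapter 2]. For a partial configuration $\eta$, let $\mu^\eta_\Lambda$ be $\mu_\Lambda$ conditioned to agree with $\eta$ in $\Lambda$, extended by ones. It increases with $\eta$ and decreases with $\Lambda$. Let $\mu^\eta$ be its limit.

We first show, as in [FP], that for every set $S$ disjoint from the domain of $\eta$,
$$\mu^\eta(\cdot\mid x_S)=\mu^{\eta\cup x_S}\quad\text{almost surely}.\tag{12}$$
Along an exhaustion, couple $X^\Lambda\sim\mu_\Lambda^\eta$ so that $X^\Lambda\downarrow X\sim\mu^\eta$. For increasing local $f$ and $\Lambda\supset\Lambda_0$,
$$\mu^{\eta\cup X_S}(f)\le\mu_\Lambda^{\eta\cup X_S^\Lambda}(f)\le\mu_{\Lambda_0}^{\eta\cup X_S^\Lambda}(f).$$
The last term eventually equals $\mu_{\Lambda_0}^{\eta\cup X_S}(f)$. So the middle term, which is $\mathbb E[f(X^\Lambda)\mid X_S^\Lambda]$, converges to the first. Multiplying by a local function of $X_S^\Lambda$ and taking expectations proves (12).

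By induction, the posterior of any exploration is $\mu^\eta$ with $\eta=x_P$.

For increasing local $f$, (12) gives
$$\mu^\eta(f\mid x_{V\setminus\Lambda})\le\mu_\Lambda^\eta(f)\downarrow\mu^\eta(f).$$
The conditional expectation of $f$ given the tail is thus at most its own mean, so it is constant. This proves (T).

For (I), condition on $\mathcal H$ and $t$. Sample the marginal of $\mu^\eta_\Lambda$ on $S\cap\Lambda$ by successive quantiles, using the given order and the innovations $u$. Call the result $Y^\Lambda$. By (12), monotonicity and induction along the finite order, $Y^\Lambda_s\ge x_s$. Since $\mathbb E Y^\Lambda_s\to\mathbb E x_s$, we get $Y^\Lambda_s\to x_s$ in probability. This proves (I).

### 7.2 A Lipschitz condition implying (I)

Write $\kappa_F^\eta$ for the $F$-marginal of $\kappa$ conditioned on $\eta$.

**Lemma 7.** *Suppose that for each finite $F\subset V$ there is a constant $c_F$ with the following property. Let $\kappa$ be the posterior of an equivariant exploration, and let $(\kappa,S,x,x')$ be jointly invariant, with both $x$ and $x'$ of law $\kappa$ given $(\kappa,S)$. Then*
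$$\mathbb E\|\kappa_F^{x_S}-\kappa_F^{x'_S}\|\le c_F\,\mathbb E\,|\{s\in S\cap V_0:x_s\ne x'_s\}|.\tag{13}$$
*Under this hypothesis, (I) holds.*

*Proof.* We argue as in the Yamada–Watanabe theorem. Let $x,x'$ be conditionally independent copies given $\mathcal H,t,u$. It suffices to show that they agree on every block.

Put $S(\tau)=\bigcup_{t_g<\tau}B_g$, and define
$$D(\tau)=\mathbb E\,|\{s\in S(\tau)\cap V_0:x_s\ne x'_s\}|,\qquad \Delta_\tau=\|\kappa_F^{x_{S(\tau)}}-\kappa_F^{x'_{S(\tau)}}\|.$$
By (1), given $\mathcal H$ and $t$, the restriction of $(x,x')$ to an initial segment is independent of the later innovations. Its law depends only on $\mathcal H$ and on that ordered segment.

The ordered set $\{g:t_g<\tau\}$ has the same law given $t_e=\tau$ as given $t_e\ge\tau$. Therefore
$$\mathbb E[\Delta_{t_e}\mid t_e=\tau]\le\frac{\mathbb E\Delta_\tau}{1-\tau}\le\frac{c_FD(\tau)}{1-\tau}.$$

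If two laws $p,p'$ on $A^B$ are sampled by successive quantiles from the same uniform variables, the results differ with probability at most $2|A||B|\,\|p-p'\|$. This follows by summing over the position of the first disagreement.

Apply this bound to $B_e$. Each site can belong to only boundedly many blocks, so invariance gives
$$D(\tau)\le\mathrm{const}\int_0^\tau\frac{D(\tau')}{1-\tau'}\,d\tau'.$$
By Gronwall's inequality, $D=0$ on $[0,1)$. ∎

### 7.3 Dobrushin's regime

Let $\Gamma_{ss'}$ be the largest total variation change in the conditional law at $s$ caused by changing the symbol at $s'$. Dobrushin's condition is
$$\gamma=\sup_s\sum_{s'}\Gamma_{ss'}<1.$$

Each posterior is a Gibbs measure with the revealed symbols as boundary condition. Its specification still satisfies Dobrushin's condition. It is therefore the unique such Gibbs measure, hence tail trivial [Ge, Chapters 7–8]. This gives (T).

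Dobrushin's comparison theorem [Ge, Theorem 8.20] gives
$$\|\kappa_F^{x_S}-\kappa_F^{x'_S}\|\le\sum_{s\in F}\sum_{s'\in S}\sum_{n\ge0}(\Gamma^n)_{ss'}1_{\{x_{s'}\ne x'_{s'}\}}.$$
Taking expectations proves (13) with $c_F=|F|/(1-\gamma)$.

### 7.4 Strongly Rayleigh measures

A measure on $\{0,1\}^V$ is *strongly Rayleigh* if the generating polynomial of each finite marginal has no zero with all variables in the open upper half-plane. We use the following facts.

- The class contains the determinantal measures of positive contractions, including both uniform spanning forests. Its members are negatively correlated. It is closed under conditioning on finitely many coordinates, finitely supported external fields, and weak limits [BBL].
- Each finite marginal is a marginal of a homogeneous strongly Rayleigh measure [BBL].
- On a finite set, the conditional laws given $x_s=0$ and given $x_s=1$ can be coupled to differ in at most one further site [PP, Proposition 2.2].
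- Strongly Rayleigh measures are tail trivial [ABZ].

By martingale convergence, all posteriors are strongly Rayleigh. So (T) holds. It remains to prove (13).

Fix a strongly Rayleigh $\kappa$ and a finite $W\subset V$. For finitely supported $\lambda$, put
$$\phi_W(\lambda)=\frac{\kappa\big(e^{\langle\lambda,x\rangle}1_{\{x_W\equiv1\}}\big)}{\kappa\big(e^{\langle\lambda,x\rangle}\big)}.$$

**Step 1: distant fields have uniformly small influence.** By homogenization and rotation, a generating polynomial $Z$ has no zero when all its variables $\zeta_s$ have positive real part. Write $Z=Z_0+\zeta_sZ_1$. Wherever $Z_1\ne0$, we must have $\operatorname{Re}(Z_0/Z_1)\ge0$. Hence
$$|\zeta_sZ_1/Z|\le|\zeta_s|/\operatorname{Re}\zeta_s.$$
Unless it vanishes identically, $\phi_W$ is a product of $|W|$ such ratios, taken for successively conditioned measures. So it is holomorphic and bounded by $2^{|W|/2}$ on $\|\operatorname{Im}\lambda\|_\infty<\pi/4$.

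Its Taylor terms at zero are therefore continuous polynomials on $c_0(V)$, and its Taylor series converges uniformly near zero. By the Bogdanowicz–Pełczyński theorem (see [Di]), every continuous polynomial on $c_0$ is a uniform limit, on bounded sets, of polynomials in finitely many coordinates.

Let $\lambda_n,\lambda'_n$ be real, finitely supported, uniformly bounded, and equal on sets $\Lambda_n\uparrow V$. The functions
$$\zeta\mapsto\phi_W(\zeta\lambda_n)-\phi_W(\zeta\lambda'_n)$$
are uniformly bounded on a strip around the real axis. By the preceding paragraph, they tend to zero near $\zeta=0$. By Vitali's theorem they tend to zero at $\zeta=1$. Hence $\phi_W$ extends continuously to each cube $[-R,R]^V$ with the product topology.

Next let $\epsilon_n$ be finitely supported vectors of signs that vanish on $\Lambda_n$. We have just shown that $\phi_W(\lambda_n+\zeta\epsilon_n)-\phi_W(\lambda_n)\to0$ for real $\zeta$. By Vitali's theorem, the derivatives at $\zeta=0$ also tend to zero. Thus
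$$\sup_{\|\lambda\|_\infty\le R}\ \sum_{s\notin\Lambda}|\partial_s\phi_W(\lambda)|\longrightarrow0\qquad(\Lambda\uparrow V),\tag{14}$$
where the supremum is over finitely supported real $\lambda$.

**Step 2: bounded invariant fields.** Let $(\kappa,\lambda,\lambda')$ be jointly invariant, with $\lambda,\lambda'\in[-R,R]^V$. Switch each coordinate from $\lambda_s$ to $\lambda'_s$ at an independent uniform time. Let $\lambda^\tau$ be the result at time $\tau$, and let $\Delta_s$ denote the effect of switching coordinate $s$.

Direct calculation gives $|\Delta_s\phi_W|\le e^{2R}|\partial_s\phi_W|$. So (14) lets us pass to the limit in the finite-dimensional Russo formula, which yields
$$\mathbb E|\phi_W(\lambda)-\phi_W(\lambda')|\le\int_0^1\mathbb E\sum_s|\Delta_s\phi_W(\lambda^\tau)|\,d\tau.$$

Switching coordinate $s$ only changes the mixture of the two conditional laws given $x_s$. Let $\omega$ be the largest order of a stabilizer. The coupling from [PP], followed by passage to the limit, gives
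$$\sum_{g\in G}|\Delta_s\phi_{gW}|\le2\omega|W|\,1_{\{\lambda_s\ne\lambda'_s\}}.$$
By mass transport,
$$\mathbb E|\phi_W(\lambda)-\phi_W(\lambda')|\le2\omega|W|\;\mathbb E\,|\{s\in V_0:\lambda_s\ne\lambda'_s\}|.\tag{15}$$
The constant does not depend on $R$.

**Step 3: conditioning.** Take $(\kappa,S,x,x')$ as in Lemma 7. Flip each symbol on $S$ independently with probability $\varepsilon$, using the same flips for $x$ and $x'$. Call the results $\tilde x$ and $\tilde x'$. Put
$$\lambda=1_S\,(2\tilde x-1)\log\frac{1-\varepsilon}{\varepsilon},$$
and define $\lambda'$ likewise. These fields differ exactly where $x_S$ and $x'_S$ differ.

Bayes' formula and martingale convergence give
$$\phi_W(\lambda)=\mathbb E\big[\kappa(x_W\equiv1\mid x_S)\ \big|\ \kappa,S,\tilde x\big].$$
As $\varepsilon\to0$, this tends to $\kappa(x_W\equiv1\mid x_S)$ in $L^2$. Indeed, that variable can be approximated by a function of $\kappa$, $S$ and finitely many symbols of $x_S$.

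Now (15) and inclusion–exclusion over $W\subset F$ prove (13).

### 7.5 Freeness

A tail trivial $\mu$ is essentially free if, for every $g\ne e$, the probability $\mu(x_s\ne x_{gs})$ is bounded away from zero for infinitely many $s$. In that case the tail event that infinitely many such disagreements occur has probability one.

In a Cayley graph, an element $g\ne e$ fixes no vertex, and fixes at most one edge at each vertex. So it moves infinitely many sites in each of our examples.

In cases 1–3, all single-site conditional probabilities are bounded below, and the condition follows.

In case 4, some orbit has a marginal $p\in(0,1)$, unless $\mu$ is a point mass. Negative correlation gives $\mu(x_s\ne x_{gs})\ge2p(1-p)$ on that orbit.

In case 5, suppose first that the graph contains a cycle. Every vertex then meets two edges lying on cycles, and such edges have marginals in $(0,1)$ in both forests. At least one of the two is moved by $g$, and negative correlation applies again. If the graph is a $d$-regular tree, the free forest is a point mass. The wired forest has edge marginal $2/d$, so either it is a point mass or the same argument applies.

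Theorem B now gives Theorem A. ∎
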